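\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\def\C{\mathbb C}
\def\h{\mathfrak h}
\def\cT{\mathcal T}

\begin{document}

\title{Non-linearizable Group Actions on Free Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{linearization problem} for the free algebra $k\langle x_1,\dots,x_n\rangle$ asks whether every action of a finite, or more generally reductive, group becomes linear after a free polynomial change of variables. For finite groups, $n=2$ and characteristic zero, Cohn proved that it does.

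We show that in general it does not. The dihedral group of order eight acts non-linearizably in four variables over every field of characteristic other than two. Over $\mathbb Q$ and $\mathbb R$ there are non-linearizable automorphisms of order four in three variables, the least number possible. Over $\C$ there are non-linearizable actions of all non-abelian nilpotent finite groups, of $S_m$ for $m\ge5$, and of all connected reductive groups with a simple factor of rank at least two. The obstruction is found by evaluating on block upper triangular matrices.
\end{abstract}

\maketitle

\section{Introduction}

Is every action of a finite or reductive group on a free algebra of characteristic zero conjugate to a linear action? For polynomial rings this is Kambayashi's problem \cite{Kam}, answered in the negative by Schwarz \cite{Sch}, Knop \cite{Kno}, and Masuda and Petrie \cite{MP}. Those examples leave the free problem open, since lifts of commutative automorphisms, when they exist, need not satisfy the relations of the group. For the free algebra, Cohn \cite{Coh} linearized finite groups in two variables. The survey \cite{KERYZ} linearizes effective actions of an $n$-dimensional torus in $n$ variables and discusses possible counterexamples for smaller tori. Recently Naurazbekova and Umirbaev \cite{NU} found a non-linearizable action of $S_3$ on free \emph{metabelian} Lie and associative algebras. To our knowledge no example was known, in characteristic zero, for the free associative algebra itself.

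Here such examples are constructed, both for finite and for connected groups. They occur in families with arbitrarily many parameters. Some of them are linear modulo any prescribed polynomial identity, so they cannot be detected in the commutative or the metabelian quotient.

The method comes from Helton, Klep and McCullough \cite{HKM}. They prove rigidity theorems for free maps by evaluating on $\left(\begin{smallmatrix}X&H\\0&Y\end{smallmatrix}\right)$ and reading off the upper right corner. We apply this test to a linearizing change of variables. The two diagonal blocks act on the corner from opposite sides, so they commute with each other, and this leaves room for non-trivial equivariant projective modules. The passage from such modules to actions follows the commutative pattern of Bass and Haboush \cite{BH} and Schwarz.

Section \ref{sec:corners} sets up the test. The main result is in Section \ref{sec:main}. Section \ref{sec:analogs} gives free analogs of the theorems of Masuda--Petrie and Knop. Explicit formulas, moduli, and a comparison with analytic free maps are in Section \ref{sec:examples}.

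\section{Actions and Their Corners}\label{sec:corners}

Throughout, $k$ is a field and $G$ is a group. Representations are finite dimensional, and actions of algebraic groups are rational.

\subsection{Actions on Free Algebras}
An {\bf action} of $G$ on $F=k\langle x_1,\dots,x_n\rangle$ is a homomorphism $G\to\Aut_kF$. It is {\bf linear} if it preserves the span of the $x_j$. It is {\bf linearizable} if it is conjugate, by an element of $\Aut_kF$, to a linear action. Equivalently, some free generating set of $F$ has a $G$-stable span.

\subsection{Equivariant Bimodules}
Fix a representation $V$ of $G$. Let $B$ be its tensor algebra, and put
\[
 A=B^{\rm op}\otimes B,\qquad f^\ell=f\otimes1,\qquad f^r=1\otimes f\qquad(f\in B).
\]
A $B$-bimodule is a right $A$-module via $m\cdot f^\ell h^r=fmh$. Each $f^\ell$ commutes with each $h^r$, and $A$ is $\mathbb N^2$-graded by the degrees in the two factors.

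An {\bf equivariant bimodule} is a right $A$-module $P$ with a linear action of $G$ such that $g(ma)=(gm)(ga)$. Its {\bf fiber} is the $G$-module $P(0)=P\otimes_Ak$, where $A\to k$ takes the constant term. A representation $X$ gives the {\bf trivial} equivariant bimodule $X_A=X\otimes A$. Equivariant maps $X_A\to X'_A$ are the invariant matrices over $A$, that is, the elements of $(\Hom(X,X')\otimes A)^G$. We write
\[
 \Lambda_X=(\End X\otimes A)^G .
\]

Suppose $P$ is an equivariant bimodule which, forgetting $G$, is free over $A$ with basis $x_1,\dots,x_d$. Then
\[
 F_P=B\oplus P\oplus (P\otimes_BP)\oplus\cdots
\]
is the free algebra on a basis of $V$ together with $x_1,\dots,x_d$, and $G$ acts on it. Modulo terms of degree two, $G$ acts on the variables by $V\oplus P(0)$. So the action is faithful whenever this representation is.

\subsection{A Linearizable Action Has a Trivial Corner}

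\begin{proposition}\label{prop:corner}
If the action of $G$ on $F_P$ is linearizable, then
\[
 V_A\oplus P\cong\big(V\oplus P(0)\big)_A
\]
as equivariant bimodules.
\end{proposition}

The proof rests on an algebraic form of \cite[Proposition 2.5 and Lemma 2.6]{HKM}; compare the Jacobian matrix of \cite{DL}. Let $\Omega$ be the free bimodule over $F=k\langle x_1,\dots,x_n\rangle$ on symbols $dx_1,\dots,dx_n$. Define the derivation $d:F\to\Omega$ by
\begin{equation}\label{eq:corner}
 f\begin{pmatrix}x&dx\\0&x\end{pmatrix}=\begin{pmatrix}f&df\\0&f\end{pmatrix}.
\end{equation}
Thus the corner of $f\left(\begin{smallmatrix}X&H\\0&Y\end{smallmatrix}\right)$ is obtained from $df$ by putting $H$ for $dx$, $X$ in the left coefficients, and $Y$ in the right coefficients.

\begin{lemma}\label{lem:chain}
The group $\Aut_kF$ acts on $\Omega$ by $\theta(a\,df\,b)=\theta(a)\,d(\theta f)\,\theta(b)$. If $f_1,\dots,f_n$ are free generators of $F$, then $df_1,\dots,df_n$ is a basis of $\Omega$.
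\end{lemma}

\begin{proof}
Define $\theta$ on $\Omega$ by this formula with $f=x_j$. By the Leibniz rule the formula then holds for all $f$, so it is compatible with composition. In particular $\theta$ is a semilinear bijection of $\Omega$. Taking $\theta(x_j)=f_j$ gives the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:corner}}]
Let $F=F_P$, and let $I$ be the ideal generated by $P$, so that $F/I=B$. Put $\Omega_B=\Omega/(I\Omega+\Omega I)$. This amounts to setting $x_1,\dots,x_d$ to zero in the diagonal blocks of \eqref{eq:corner}.

The map $P\to\Omega_B$ induced by $d$ is a bimodule map, because the other terms in the Leibniz rule lie in $I\Omega+\Omega I$. Together with $d:V\to\Omega_B$ it gives an equivariant map $V_A\oplus P\to\Omega_B$. This map carries a basis to a basis, so it is an isomorphism.

If $L$ is the $G$-stable span of a free generating set, then Lemma \ref{lem:chain} gives $\Omega_B\cong L_A$. Comparing fibers shows $L\cong V\oplus P(0)$.
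\end{proof}

\section{A Finite Group Need Not Act Linearly}\label{sec:main}

The following theorem answers the linearization problem.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic other than two.
\begin{enumerate}[\rm (1)]
\item For every $n\ge4$, the dihedral group of order eight has a faithful action on $k\langle x_1,\dots,x_n\rangle$ which is not linearizable.
\item If $-1$ is not a square in $k$, then for every $n\ge3$ the algebra $k\langle x_1,\dots,x_n\rangle$ has an automorphism of order four which is not conjugate to a linear automorphism.
\end{enumerate}
\end{theorem}

We first give a general construction, which is used again in Section \ref{sec:analogs}. Its data are a representation $W$, a scalar $\zeta\in k\setminus\{0,1\}$, and $S,T\in\Lambda_W$ such that
\begin{enumerate}[\rm (a)]
\item $S=\sigma\otimes y^\ell$, where $0\ne y\in V$ and $\sigma\in\GL(W)$ is diagonalizable over $k$;
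\item the entries of $T$ lie in $B^r$ and have no constant term;
\item $\sigma T=\zeta T\sigma$.
\end{enumerate}
Since left and right variables commute, $ST=\zeta TS$. Consider the equivariant bimodule
\begin{equation}\label{eq:P}
 P=\{v\in W_A:\ (1-T)v\in(1-S)W_A\}.
\end{equation}

\begin{proposition}\label{prop:twist}
Let $P$ be as in \eqref{eq:P}.
\begin{enumerate}[\rm (1)]
\item $P$ is free over $A$, $P(0)\cong W$, and $P\oplus W_A\cong W_A\oplus W_A$ equivariantly.
\item Let $D$ be an $\mathbb N^2$-graded domain, and let $\pi:\Lambda_W\to D$ be a graded $k$-algebra homomorphism which kills every map factoring equivariantly through $V_A$. If $\pi(S)\ne0$ and $\pi(T)\ne0$, then the action on $F_P$ is not linearizable.
\end{enumerate}
\end{proposition}

The second part uses a version of the non-principal ideals of Ojanguren--Sridharan \cite{OS} and Stafford \cite{Sta}.

\begin{lemma}\label{lem:ideal}
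Let $D$ be an $\mathbb N^2$-graded domain over $k$. Suppose $0\ne S\in D_{1,0}$, $0\ne T\in\bigoplus_{j\ge1}D_{0,j}$ and $ST=\zeta TS$, with $\zeta\in k\setminus\{0,1\}$. Then the right ideal
\[
 K=\{\lambda\in D:(1-T)\lambda\in(1-S)D\}
\]
is not principal.
\end{lemma}

\begin{proof}
Both degrees, $\deg_1$ and $\deg_2$, are additive on products. Put
\[
 \lambda_1=(1-S)(1-\zeta S),\qquad
 \lambda_2=(1-S)(1-T)+(1-\zeta^{-1})T .
\]
Since $T(1-\zeta S)=(1-S)T$, we have $\lambda_1\in K$. Also $\lambda_2=(1-\zeta^{-1}T)-S(1-T)$ and $(1-T)S=S(1-\zeta^{-1}T)$. Hence $(1-T)\lambda_2=(1-S)(1-T)(1-\zeta^{-1}T)$, and $\lambda_2\in K$.

Suppose $K=cD$. Then $c$ divides $\lambda_1$, so $\deg_2c=0$. Taking the part of second degree zero in $(1-T)c=(1-S)\mu$ gives $c\in(1-S)D$. Thus $\lambda_2\in(1-S)D$, and so $T\in(1-S)D$. This is impossible, since $T\neq0$ and $\deg_1T=0$.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:twist}}]
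As $1-S$ is injective, projection on the second coordinate identifies the kernel of the row
\[
 \rho=(1-S,\ 1-T):W_A\oplus W_A\to W_A
\]
with $P$. The identity $(1-S)(T-\zeta)+(1-T)(1-\zeta S)=1-\zeta$ provides a right inverse $\rho^+$ of $\rho$ with entries in $\Lambda_W$. Hence $P\oplus W_A\cong W_A\oplus W_A$, and $P(0)$ is the kernel of $(1,1):W\oplus W\to W$.

To find a basis, put $s=y^\ell$. Let $\Pi_\alpha$ be the spectral projections of $\sigma$, and choose $e_\alpha\in k[s]$ with $e_\alpha(\beta^{-1})=\delta_{\alpha\beta}$ for all eigenvalues $\alpha,\beta$. By (c), $\Pi_\alpha T\Pi_\alpha=0$. Since $s$ commutes with the entries of $T$, the matrix
\[
 u=\prod_\alpha\big(1+e_\alpha(s)\Pi_\alpha T\big),
\]
with the factors in any fixed order, is invertible. At $s=\alpha^{-1}$ we have
\[
 \Pi_\alpha(1-T)u=\Pi_\alpha(1-T)(1+\Pi_\alpha T)=\Pi_\alpha .
\]
Now $1-S=\sum(1-\alpha s)\Pi_\alpha$, so $(1-T)u=1+(1-S)w$ for some matrix $w$. Thus $uv\in P$ if and only if $v\in(1-S)W_A$. The columns of
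\begin{equation}\label{eq:Phi}
 \Phi=u\,(1-S)
\end{equation}
are therefore a basis of $P$. This proves (1).

Suppose the action is linearizable. Proposition \ref{prop:corner} gives an equivariant isomorphism $W_A\oplus V_A\to\ker\rho\oplus V_A$. Let $\varepsilon=1-\rho^+\rho$, a projection onto $\ker\rho$. The component $W_A\to\ker\rho$ of the isomorphism is a column $c$ over $\Lambda_W$. The component $\ker\rho\to W_A$ of its inverse, composed with $\varepsilon$, is a row $r$. We have $\rho c=0$, and $cr-\varepsilon$ factors through $V_A$. Hence $\pi(c)\pi(r)=\pi(\varepsilon)$, so the single column $\pi(c)$ generates the kernel of $\pi(\rho):D^2\to D$. The second coordinates of this kernel form the right ideal of Lemma \ref{lem:ideal} for $\pi(S)$ and $\pi(T)$. That ideal is not principal, a contradiction.
\end{proof}

\begin{lemma}\label{lem:domain}
If $W$ is irreducible over $k$, then $\Lambda_W$ is a domain.
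\end{lemma}

\begin{proof}
It suffices to consider bihomogeneous elements $\alpha=\sum\alpha_w\otimes w$ and $\beta=\sum\beta_v\otimes v\ne0$, written in terms of monomials of $A$. The products $wv$ are distinct. So $\alpha\beta=0$ implies $\alpha_w\beta_v=0$ for all $w,v$. Since $\beta$ is invariant, the sum of the ranges of the $\beta_v$ is $G$-stable, and hence is $W$. Thus $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
Let $W=k^2$ and
\[
 \sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
 \tau=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \gamma=\tau\sigma .
\]
For (1), take $G=\langle\sigma,\tau\rangle$. Let $V$ be spanned by $y$, $z$ and $n-4$ fixed vectors, where $\sigma$ fixes $y$ and negates $z$, while $\tau$ negates $y$ and fixes $z$. Let $p\in B$ be any nonzero element on which $G$ acts as it does on $z$.

For (2), take $G=\langle\gamma\rangle$. Let $V$ be spanned by $y$ and $n-3$ fixed vectors, with $\gamma y=-y$. Let $p\in k[y]$ be any nonzero odd polynomial.

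In both cases
\begin{equation}\label{eq:ST}
 S=\sigma\otimes y^\ell,\qquad T=2\tau\otimes p^r
\end{equation}
are invariant and satisfy (a)--(c) with $\zeta=-1$. The representation $W$ is faithful. It is also irreducible; in case (2) this is because $\gamma^2=-1$ and $-1$ is not a square. So $\Lambda_W$ is a domain. The element $-1\in G$ negates $W_A$ and fixes $V_A$, so there is no nonzero equivariant map $W_A\to V_A$. Proposition \ref{prop:twist} now applies with $D=\Lambda_W$ and $\pi$ the identity. The free algebra $F_P$ has $\dim V+2=n$ generators.
\end{proof}

\subsection{Sharpness of the Theorem}
In characteristic zero, every finite group of automorphisms of $k\langle x_1,x_2\rangle$ is conjugate to a linear group \cite{Coh}. So the bound $n\ge3$ in Theorem \ref{thm:main}(2) cannot be lowered.

The conclusion cannot be strengthened to stable non-linearizability for these actions. By Proposition \ref{prop:twist}(1), they become linearizable once two new variables, transforming by $W$, are adjoined. Nor can polynomial changes of variables be replaced by entire ones; see Section \ref{sec:entire}.

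\section{Two Analogs of Commutative Theorems}\label{sec:analogs}

In this section $k=\C$.

\subsection{Further Finite Groups}
Masuda and Petrie \cite{MP} found non-linearizable actions on affine space for various non-abelian finite groups. Here is a free counterpart. As usual, $G'$ denotes the commutator subgroup.

\begin{theorem}\label{thm:finite}
Let $G$ be a finite group with an irreducible representation $W$ whose restriction to $G'$ is reducible. Suppose that $G/\ker W$ has a non-trivial center, or has a faithful irreducible representation not isomorphic to $W$. Then, for all large $n$, $G$ has a faithful non-linearizable action on $\C\langle x_1,\dots,x_n\rangle$.
\end{theorem}

\begin{corollary}
The conclusion holds for $S_m$ with $m\ge5$. It also holds for every non-abelian solvable finite group having no quotient $\mathbb F_q\rtimes\mathbb F_q^\times$ with $q\ge3$. In particular, it holds for all non-abelian finite groups which are nilpotent or of odd order.
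\end{corollary}

\begin{proof}
For $S_m$, take $W$ attached to a self-conjugate partition. It is faithful, reducible on $A_m$, and different from the standard representation.

For solvable $G$, take a non-abelian quotient $\bar G$ all of whose proper quotients are abelian. Then $\bar G'$ is abelian and is the only minimal normal subgroup. So every irreducible representation of $\bar G$ of degree greater than one is faithful, and is reducible on $\bar G'$. If there are two of them, the theorem applies. By \cite{Sei}, a finite group with exactly one is either an extraspecial $2$-group, which has a non-trivial center, or $\mathbb F_q\rtimes\mathbb F_q^\times$ with $q\ge3$. The latter groups have even order and are not nilpotent, and groups of odd order are solvable.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:finite}}]
The abelian group $G/G'$ acts on $\End_{G'}W$. This space has dimension greater than one, and its invariants are the scalars. So there are a linear character $\chi\ne1$ and $\sigma\ne0$ with $g\sigma g^{-1}=\chi(g)\sigma$. By Schur's lemma $\sigma$ is invertible, and we may assume $\sigma^m=1$, where $m$ is the order of $\chi$. The group permutes the $m$ eigenspaces $W_j$ of $\sigma$ transitively. Put
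\[
 \cT_\zeta=\{\theta\in\End W:\sigma\theta=\zeta\theta\sigma\},\qquad
 \cT=\bigoplus_{\zeta\ne1}\cT_\zeta=\bigoplus_{i\ne j}\Hom(W_i,W_j).
\]
Each $\cT_\zeta$ is $G$-stable, and the trace form puts it in duality with $\cT_{\zeta^{-1}}$.

We claim that $\cT$ is not a sum of copies of $W$. To prove this we may assume that $W$ is faithful. A non-trivial central element fixes $\cT$ and acts on $W$ by a scalar other than $1$, which settles the first case.

In the second case, suppose $\cT$ is a sum of copies of $W$; their number is $(1-\frac1m)\dim W$. The character $\psi$ of $W$ is then real, as $\cT$ is self-dual. It vanishes off $\ker\chi$. For $g\in\ker\chi$, let $\psi_j(g)$ be the trace on $W_j$. The character of $\cT$ at $g$ is
\[
 (1-\tfrac1m)\psi(1)\psi(g)=\psi(g)^2-\sum_j|\psi_j(g)|^2\le(1-\tfrac1m)\psi(g)^2 .
\]
Since $W$ is faithful, it follows that $\psi(g)\le0$ for all $g\ne1$. Let $\eta$ be another faithful irreducible character. Orthogonality of $\psi$ to $1$ and $\eta$ gives $\sum_g\psi(g)(\eta(1)-\operatorname{Re}\eta(g))=0$. The second factor is positive for $g\ne1$. So $\psi$ vanishes off the identity, contradicting $\sum_g\psi(g)=0$. This proves the claim.

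Choose $\zeta\ne1$ and an irreducible $E\subseteq\cT_{\zeta^{-1}}$ with $E\not\cong W$. Let $\eta_i$ be a basis of $E$, and let $\theta_i$ be the dual basis of a subrepresentation of $\cT_\zeta$ dual to $E$. Put
\[
 V=\C y\oplus E\oplus V_1 .
\]
Here $G$ acts on $y$ by $\chi^{-1}$, and $V_1$ is the sum of all irreducible representations other than $W$ and any number of trivial ones. Write $t_i$ for the copy of $\eta_i$ in $V$. Then $S=\sigma\otimes y^\ell$ and $T=\sum\theta_i\otimes t_i^r$ satisfy (a)--(c). Moreover $V\oplus W$ is faithful, and $V$ does not contain $W$.

Let $D=\C\langle s,t\rangle/(st-\zeta ts)$, a bigraded domain. Define an equivariant homomorphism $A\to\End(W^*)\otimes D$ by
\[
 y^\ell\mapsto(\sigma^{-1})^{\top}\otimes s,\qquad t_i^r\mapsto\eta_i^{\top}\otimes t,
\]
sending $y^r$, $t_i^\ell$, $V_1^\ell$ and $V_1^r$ to zero. The two displayed images commute because $\eta_i\sigma^{-1}=\zeta^{-1}\sigma^{-1}\eta_i$. Under this homomorphism an equivariant map $X_A\to X'_A$ induces a map
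\[
 (X\otimes W^*)^G\otimes D\to(X'\otimes W^*)^G\otimes D,
\]
compatibly with composition. For $X=W$ this module is $D$, and for $X=V$ it is zero. We obtain a graded homomorphism $\pi:\Lambda_W\to D$ killing all maps which factor through $V_A$. Finally, $\pi(S)=s$. The operator $\sum\theta_i\eta_i$ is a scalar with trace $\dim E$, so $\pi(T)=\frac{\dim E}{\dim W}\,t$. Apply Proposition \ref{prop:twist}.
\end{proof}

\subsection{A Free Knop Theorem}
Knop \cite{Kno} proved that every non-abelian connected reductive group acts non-linearizably on some affine space. The following actions are of a different kind, in that their commutative images \emph{are} linearizable.

\begin{theorem}\label{thm:connected}
Let $G$ be a connected reductive group whose Lie algebra has a simple ideal $\h$ of rank at least two. For all large $n$ there is a faithful non-linearizable action of $G$ on $\C\langle x_1,\dots,x_n\rangle$ such that the induced action on $\C[x_1,\dots,x_n]$ is linearizable.
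\end{theorem}

Let $V=\h\oplus V_1$ with $V_1$ faithful. The adjoint group of $\h$ is a quotient of $G$. Choose an irreducible representation $U$ of it which has regular highest weight $\lambda$ and does not occur in $V$. Let $\xi_i$ be an orthonormal basis of $\h$ for the Killing form. An equivariant bilinear map $\Theta:\h\times\h\to\End U$ is identified with the element
\[
 \sum\Theta(\xi_i,\xi_j)\otimes\xi_i^\ell\xi_j^r\in\Lambda_U .
\]
The next two lemmas show that $1-\Theta$ is invertible modulo the other irreducible representations, and yet need not be a block of an automorphism. This strategy is that of \cite{MP}.

\begin{lemma}\label{lem:nil}
For every such $\Theta$ there are a representation $Y$ not containing $U$ and an equivariant map $\iota:Y_A\to U_A$ such that $(1-\Theta,\ \iota):U_A\oplus Y_A\to U_A$ is onto.
\end{lemma}

\begin{proof}
Let $N'$ be the $A$-submodule of $U_A$ generated by all isotypic components of type other than $U$, and put $N=U_A/N'$. As a $G$-module $N$ is a sum of copies of $U$. So the Casimir element $C=\sum\xi_i^2$ acts on $N$ as a scalar. Expanding $C(va)$ gives
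\begin{equation}\label{eq:cas}
 2\sum_i(\xi_iv)(\xi_ia)+v\,(Ca)=0\qquad(v\in N,\ a\in A).
\end{equation}
Let $e\in\h$ be a highest root vector. Write \eqref{eq:cas} for $a=e^\ell e^r$. Subtract \eqref{eq:cas} for $a=e^\ell$ multiplied by $e^r$, and \eqref{eq:cas} for $a=e^r$ multiplied by $e^\ell$. As left and right variables commute, what remains is
\[
 2v\sum_i[\xi_i,e]^\ell\,[\xi_i,e]^r=0 .
\]
Now $\sum[\xi_i,e]\otimes[\xi_i,e]$ is $e\otimes e$ times the squared length of the highest root. Hence $e^\ell e^r\in\Ann N$. This ideal is $G$-stable, and left and right variables commute, so
\[
 (ge)^\ell A\,(ge)^r\subseteq\Ann N\qquad(g\in G).
\]

Let $\mathfrak p$ be a prime ideal of $A$ containing $\Ann N$. For each $g$, either $(ge)^\ell\in\mathfrak p$ or $(ge)^r\in\mathfrak p$. Both conditions are Zariski closed and $G$ is irreducible, so one of them holds for all $g$. Since $Ge$ spans $\h$, we get $\h^\ell\h^r\subseteq\mathfrak p$. Thus the entries of $\Theta$ lie in the prime radical of $A/\Ann N$. A matrix over the prime radical is nilpotent \cite[\S10]{Lam}, so $\Theta^jU_A\subseteq N'$ for some $j$.

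Choose a finite dimensional $G$-submodule $Y\subseteq U_A$, not containing $U$, with $\Theta^jU_A\subseteq YA$. Let $\iota$ be the induced map. The range of $(1-\Theta,\ \iota)$ contains the ranges of $1-\Theta^j$ and $\Theta^j$.
\end{proof}

\begin{lemma}\label{lem:trace}
There is an antisymmetric $\Theta$ with the following property. If $L$ is a representation not containing $U$, then no equivariant automorphism of $U_A\oplus L_A$ has $1-\Theta$ as its upper left block.
\end{lemma}

\begin{proof}
Let $J_a$ denote the action of $a\in\h$ on $U$. Let $\mathfrak t$ be the Cartan subalgebra and $v$ a highest weight vector. We use a special case of the multiplicity formula of \cite{PRV}: since $\lambda$ is regular, for every $q\in\mathfrak t^*$ there is an equivariant linear map $Q:\h\to\End U$ with $Q_av=q(a)v$ for $a\in\mathfrak t$. As $\dim\mathfrak t\ge2$, we may take $q$ independent of $\lambda$. Then
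\[
 c(a,b)=J_aQ_b-Q_aJ_b
\]
is equivariant and does not vanish identically on $v$. Equivariance of $Q$ gives $[J_a,Q_b]=Q_{[a,b]}=[Q_a,J_b]$. Hence
\[
 c(a,b)=Q_bJ_a-J_bQ_a=-c(b,a).
\]
From this second expression, for $g\in G$,
\[
 \tr\big(g^{-1}c(a,b)\big)=\tr(J_ag^{-1}Q_b)-\tr(Q_ag^{-1}J_b)=\tr\big(g^{-1}c(ga,b)\big).
\]
By antisymmetry the same invariance holds in $b$. Writing $\h^g$ for the fixed space of $g$, we conclude that
\begin{equation}\label{eq:cg}
 \sum_{i,j}\tr\big(g^{-1}c(\xi_i,\xi_j)\big)\,\xi_i\otimes\xi_j\in\h^g\otimes\h^g .
\end{equation}
The natural bilinear form on $\End U\otimes\bigwedge^2\h$ is non-degenerate and invariant, so it stays non-degenerate on the invariants. Choose an antisymmetric equivariant $\Theta$ with
\begin{equation}\label{eq:pair}
 \sum_{i,j}\tr\big(c(\xi_i,\xi_j)\,\Theta(\xi_i,\xi_j)\big)\ne0 .
\end{equation}

Suppose $\Psi$ is an equivariant automorphism of $U_A\oplus L_A$ with upper left block $1-\Theta$. Its constant term $\Psi(0)$ is block diagonal with upper left block $1$. Replacing $\Psi$ by $\Psi(0)^{-1}\Psi$, we may assume $\Psi(0)=1$.

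Regard $a\in\h$ as a linear form on $V$, by the Killing form on $\h$ and by zero on $V_1$. Evaluate the left variables at $sa$ and the right variables at $tb$. This gives an invertible matrix over $\C[s,t]$,
\[
 \Psi(sa,tb)=1+s\Psi_1(a)+t\Psi_2(b)+st\,\Psi_{12}(a,b)+\cdots .
\]
Let $K$ be a maximal compact subgroup of $G$. Take $g\in K$ and $a,b\in\h^g$. Then $\Psi(sa,tb)$ commutes with the diagonalizable operator $g$. On each eigenspace of $g$ its determinant is a unit of $\C[s,t]$, and hence is $1$. The coefficient of $st$ in $\log\det$ therefore vanishes on each eigenspace, and so
\begin{equation}\label{eq:logdet}
 \tr\Big(g\big(\Psi_{12}(a,b)-\Psi_1(a)\Psi_2(b)\big)\Big)=0 .
\end{equation}
The upper left blocks of $\Psi_1$, $\Psi_2$ and $\Psi_{12}$ are $0$, $0$ and $-\Theta$. Also $\Psi_2(b)$ commutes with $g$, so
\[
 \tr_U\big(g\,\Psi_1^{UL}(a)\Psi_2^{LU}(b)\big)=\tr_L\big(g\,\Psi_2^{LU}(b)\Psi_1^{UL}(a)\big).
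\]
Thus \eqref{eq:logdet} takes the form
\[
 \tr_U\big(g\,\Theta(a,b)\big)=\tr_L\big(g\,\Xi(a,b)\big)\qquad(a,b\in\h^g),
\]
where $\Xi:\h\times\h\to\End L$ is bilinear and independent of $g$. By \eqref{eq:cg}, for every $g\in K$,
\[
 \sum_{i,j}\tr_U\big(g^{-1}c(\xi_i,\xi_j)\big)\Big(\tr_U\big(g\,\Theta(\xi_i,\xi_j)\big)-\tr_L\big(g\,\Xi(\xi_i,\xi_j)\big)\Big)=0 .
\]
Integrate over $K$ and use Schur orthogonality. The terms involving $L$ give zero, since $L$ does not contain $U$. The others give the sum \eqref{eq:pair} divided by $\dim U$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:connected}}]
Take $\Theta$ from Lemma \ref{lem:trace} and $\rho=(1-\Theta,\ \iota)$ from Lemma \ref{lem:nil}. Since $G$ is reductive, $\rho$ splits equivariantly. Let $Z$ be a trivial representation of any dimension at least $\dim U$, and put
\[
 P=\ker\rho\oplus Z_A .
\]
Since $\ker\rho\oplus U_A\cong U_A\oplus Y_A$, the $A$-module $P$ is free. Its fiber is $Y\oplus Z$. The action on $F_P$ is faithful because $V$ is.

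The representation $L=Y\oplus Z\oplus V$ does not contain $U$. Extend $\rho$ by zero to a split surjection $U_A\oplus L_A\to U_A$, whose kernel is $P\oplus V_A$. If the action were linearizable, this kernel would be isomorphic to $L_A$ by Proposition \ref{prop:corner}. Then $\rho$ would be the first row of an equivariant automorphism of $U_A\oplus L_A$, contrary to Lemma \ref{lem:trace}.

Let $\bar B$ be the symmetric algebra of $V$. The abelianization of $F_P$ is the symmetric algebra over $\bar B$ of $P\otimes_A\bar B$, where $v^\ell$ and $v^r$ both map to $v$. Being antisymmetric, $\Theta$ maps to zero, and $\rho$ becomes $(1,\ \bar\iota)$. Hence $P\otimes_A\bar B\cong(Y\oplus Z)\otimes\bar B$ equivariantly, and the commutative action is linearizable.
\end{proof}

These theorems do not treat every group. Over $\C$ we do not know whether abelian groups, $S_3$ or $\mathrm{SL}_2$ have non-linearizable actions on free algebras, nor whether there are examples in three variables.

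\section{Actions in Three and Four Variables, Examples}\label{sec:examples}

We return to the smallest actions of Theorem \ref{thm:main}, given by \eqref{eq:ST}.

\subsection{Explicit Formulas}
Put $s=y^\ell$, $a=(1+s)p^r$ and $b=(1-s)p^r$. These elements of $A$ commute, and \eqref{eq:Phi} becomes
\[
 u=\begin{pmatrix}1+ab&a\\b&1\end{pmatrix},\qquad
 \Phi=u\begin{pmatrix}1-s&0\\0&1+s\end{pmatrix}.
\]
Let $x_1,x_2$ be the columns of $\Phi$, and let $\Phi^g$ be obtained by applying $g$ to its entries. Then $g(x_j)=\sum_ix_i\cdot(M_g)_{ij}$, where $\Phi M_g=g\,\Phi^g$. Using $a(1-s)=b(1+s)$, one finds
\[
 M_\sigma=\sigma,\qquad M_\tau=\begin{pmatrix}-a^3&1-ab\\1+ab+a^2b^2&b^3\end{pmatrix}.
\]
Up to the order of the basis, $M_\tau$ is the matrix of Schwarz's action as written in \cite{FM}. Here its two commuting variables are realized by multiplications on opposite sides. Put
\begin{align*}
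 f_1&=x_2+(1-y^2)\,x_2\,p^2+(1-y^2)^2\,x_2\,p^4-(1+y)^3\,x_1\,p^3,\\
 f_2&=x_1-(1-y^2)\,x_1\,p^2+(1-y)^3\,x_2\,p^3 .
\end{align*}
The dihedral action on $k\langle y,z,x_1,x_2\rangle$, for instance with $p=z$, is
\begin{equation}\label{eq:dihedral}
\begin{split}
 \sigma&:(y,z,x_1,x_2)\mapsto(y,-z,x_1,-x_2),\\
 \tau&:(y,z,x_1,x_2)\mapsto(-y,z,f_1,f_2).
\end{split}
\end{equation}
The automorphism of order four of $k\langle y,x_1,x_2\rangle$, for instance with $p=y$, is
\[
 \gamma_p:(y,x_1,x_2)\mapsto(-y,f_1,-f_2).
\]

\subsection{An Action Which No Given Identity Detects}
Let $I$ be any nonzero ideal of $k\langle y,z,x_1,x_2\rangle$ which is stable under all endomorphisms. An example is the ideal of identities of $m\times m$ matrices. Then $I$ meets $k\langle y,z\rangle$ non-trivially and is stable under changes of sign of the variables. So it contains a nonzero $p\in k\langle y,z\rangle$ which is even in $y$ and odd in $z$. For this $p$ the action \eqref{eq:dihedral} is linear modulo $I$, yet it is not linearizable. With $p=y(yz-zy)$, for instance, it is linear on commuting variables.

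\subsection{Families of Inequivalent Actions}

\begin{proposition}
Let $p,q$ be nonzero odd polynomials in one variable.
\begin{enumerate}[\rm (1)]
\item If the actions \eqref{eq:dihedral} given by $p(z)$ and $q(z)$ are conjugate, then $q(z)=p(\mu z)$ for some $\mu\in k^\times$.
\item If $-1$ is not a square in $k$ and $\gamma_p$ is conjugate to $\gamma_q$, then $p=q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $P_p,P_q$ for the two bimodules. The ideal $I=(x_1,x_2)$ is generated by the elements which $-1\in G$ negates, and $I/I^2$ is the bimodule in question. So a conjugating automorphism induces an equivariant automorphism of $B$ and a compatible semilinear isomorphism $P_p\to P_q$.

In case (1), the induced automorphism of $k[y,z]$ sends $y$ to an irreducible polynomial which is odd in $y$, that is, to $\lambda y$. Likewise it sends $z$ to $\mu z$. In case (2) it sends $y$ to $\lambda y$, and we put $\mu=\lambda$.

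Specialize $A$ to $k[s,t]$. In case (1), evaluate the left variables $(y,z)$ at $(s,0)$ and the right ones at $(0,t)$. In case (2), put $y^\ell=s$ and $y^r=t$. Then $P_q$ becomes
\[
 E_q=\{v\in k[s,t]^2:\ v_1=2q(t)v_2\text{ at }s=1,\quad v_2=2q(t)v_1\text{ at }s=-1\},
\]
which has a basis of determinant $1-s^2$. We obtain an equivariant linear isomorphism $Z$ from $E'=\{v(\lambda s,\mu t):v\in E_p\}$ onto $E_q$.

The matrices $(1-\lambda^2s^2)Z$ and $(1-s^2)Z^{-1}$ lie in $(\End W\otimes k[s,t])^G$. This ring is a bigraded domain, by the proof of Lemma \ref{lem:domain}. Hence $Z$ does not involve $t$. The vectors of $E_q$ not involving $t$ form $(1-s^2)k[s]^2$, and those of $E'$ form $(1-\lambda^2s^2)k[s]^2$. Therefore
\[
 Z=\frac{1-s^2}{1-\lambda^2s^2}\,Z_0,
\]
where $Z_0$ is a unit of the domain. So $Z_0$ is a constant matrix commuting with $G$. Comparing determinants of bases gives $\lambda^2=1$, and thus $Z=Z_0$.

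At $(s,t)=(1,0)$ the values of $E_q$ form the line $v_1=0$. The values of $E'$ form the same line if $\lambda=1$, and the line $v_2=0$ if $\lambda=-1$. In case (1), $Z_0$ is scalar, so $\lambda=1$. In case (2) we may assume $\lambda=1$, by composing the conjugating automorphism with $\gamma_q$ if necessary. Then $Z_0$ belongs to the field $k[\gamma]$ and preserves a line, so again it is scalar. In both cases $E'=E_q$, which gives $q(t)=p(\mu t)$.
\end{proof}

Thus the polynomials $p(t)=t+c_1t^3+\dots+c_mt^{2m+1}$ give, for every $m$, an $m$-parameter family of pairwise non-conjugate actions.

\subsection{Linearization by an Entire Free Map}\label{sec:entire}
Let $k=\C$. The action \eqref{eq:dihedral} is linearized by a bianalytic free map in the sense of \cite{HKM}. To see this, put $t=p^r$ and
\[
 N=\tfrac12(1+S)T=\begin{pmatrix}0&a\\b&0\end{pmatrix},\qquad
 C=\Phi^{-1}e^{N}(1-S)=(1-S)^{-1}u^{-1}e^{N}(1-S).
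\]
At $s=\pm1$ we have $e^N=u$. So $u^{-1}e^N-1$ is divisible by $1-s^2=(1-S)(1+S)$, and $C$ is an entire function of $(s,t)$, with $\det C=1$.

At a tuple of matrices $(Y,Z,X_1,X_2)$, interpret $s$ and $t$ as the commuting operators of left multiplication by $Y$ and right multiplication by $p(Y,Z)$. Then $x_j'=\sum_ix_i\cdot C_{ij}$, together with $y$ and $z$, defines an entire free map. Its inverse is the entire free map given by $C^{-1}$. Since $e^N(1-S)$ is invariant, $M_gC^g=Cg$ for all $g\in G$. Hence $G$ acts linearly on $y,z,x_1',x_2'$, although by Theorem \ref{thm:main} no polynomial change of variables achieves this.

\end{document}
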